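# Ergodicity of generic quantum spin systems and the instability of many-body localization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the infinite temperature dynamics of a generic translation invariant quantum spin system on $\mathbb Z^d$, $d\ge2$, with exponentially decaying interactions is weakly mixing. For disordered systems we prove that an arbitrarily small random interaction of this range destroys every local integral of motion, at any strength of the disorder. In one dimension the same holds for interactions that decay more slowly than exponentially.

## Introduction

An infinite system of quantum spins is ergodic if the time average of each observable equals its equilibrium value. At infinite temperature this means that the constants are the only conserved square integrable observables. Questions of this kind go back to the algebraic formulation of statistical mechanics [Ro, Si]. Typical interactions are expected to be ergodic, but to our knowledge this has been proved only for solvable models, such as the XY chain [Ar] or, in discrete time, dual-unitary circuits [BKP].

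The competing possibility is many-body localization [BAA], where the integrals of motion of a strongly disordered system survive all small perturbations. Imbrie [Im] derived this for a spin chain under an assumption on level spacings. De Roeck and Huveneers [DH] predicted that localization is unstable in two situations: always when $d\ge2$, and for interactions decaying more slowly than exponentially when $d=1$.

In this paper we prove instability and generic ergodicity in these two situations. We use the class of perturbations familiar from the stability theory of quantum phases [BHM]: sums of terms supported on cubes, with norms decaying in the side length. Our perturbations act on all the spins of a cube, and the proof does not use the rare regions of [DH]. The prediction for a given finite range Hamiltonian therefore remains open, as does ergodicity at finite temperature.

The closest general result we know in infinite volume is that of Ampelogiannis and Doyon [AD], who prove ergodicity along almost every ray in space-time. Their theorem cannot include the time axis, since it applies to the classical Ising interaction. Shiraishi [Sh] excludes conserved quantities with finitely supported densities in certain chains, but not those with tails. Thermalization has been studied in finite volume for translation invariant Hamiltonians [KLW, HH, PC]. Delocalization by a random matrix acting on the whole Hilbert space was proposed by Deutsch [De]; see [Be, vSW] for rigorous results. Finite volume eigenvectors describe the limit in which time tends to infinity first, so they do not detect a quantity whose lifetime diverges with the volume. We need an estimate on the relaxation time that is independent of the volume.

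Our argument has a parallel in the work of Froese, Halasan and Hasler [FHH], and one step uses a formula of theirs. On the product of a tree with a finite graph, they regard the forward Green functions as points $X+iY$ of the Siegel upper half space. Their recursion is an average followed by a Möbius map. A projection formula for weights of the form $Z^*Y^{-1}Z$ keeps the Green function away from the boundary, and this gives extended states.

For us the configurations of one large cube play the part of the tree, in the spirit of [AGKL], and the rest of the system is the finite graph. This graph is arbitrarily large and there is no free fixed point, so the compactness argument of [FHH] is not available. We instead estimate the trace of a similar weight, integrated over the energy. This shows that the cube leaves a typical exponentially small subspace within the golden rule time, whatever happens outside. The translates of an integral of motion would confine it to such subspaces.

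## The model and the main results

Place a spin $\mathbb C^2$ at each site of $\mathbb Z^d$. Let $\mathcal A$ be the algebra of quasi-local observables and $\tau$ its normalized trace. Put $\|A\|_p=\tau(|A|^p)^{1/p}$ and let $\|A\|$ be the operator norm. Let $L^2$ be the completion of $\mathcal A$ in $\|\cdot\|_2$, and $\mathcal M\subset L^2$ the von Neumann algebra generated by $\mathcal A$. The translate of $A$ by $x$ is written $A_x$.

An interaction assigns to each cube $Q$, of side $\ell(Q)$, a self-adjoint $\Psi_Q$ supported in $Q$. We fix a sequence $J_\ell>0$ and always assume that
$$
\|\Psi_Q\|\le Ke^{-\ell(Q)^\gamma},\qquad J_\ell\le Ke^{-\ell^\gamma}\tag{1}
$$
for some $K<\infty$ and $\gamma\in(0,1)$.

The evolutions $\alpha^\Lambda_t$ generated by $\sum_{Q\subset\Lambda}\Psi_Q$ converge, as $\Lambda\uparrow\mathbb Z^d$, to a group $\alpha_t$ of automorphisms. It preserves $\tau$ and so extends to $\mathcal M$ and $L^2$. If $A$ is supported in $X\subset\Lambda$ and $r=\operatorname{dist}(X,\Lambda^c)$, then
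$$
\|\alpha_t(A)-\alpha_t^\Lambda(A)\|\le C|X|\,\|A\|\,e^{C|t|-r^\gamma/2},\qquad C=C(d,K,\gamma).\tag{2}
$$
The same bound holds when $\alpha_t$ is the evolution on a torus containing $\Lambda$. These are the Lieb–Robinson estimates of [NSY, Section 3], for the decay function $(1+r)^{-d-1}e^{-r^\gamma/2}$.

We call $\alpha_t$ *ergodic* if
$$
\lim_{T\to\infty}\Big\|\frac1T\int_0^T\alpha_t(A)\,dt-\tau(A)\Big\|_2=0\qquad\text{for all }A\in\mathcal A.
$$
Equivalently, every invariant element of $L^2$ is a scalar. We call it *weakly mixing* if
$$
\lim_{T\to\infty}\frac1T\int_0^T\big|\tau(A\,\alpha_t(B))-\tau(A)\tau(B)\big|^2dt=0\qquad\text{for all }A,B\in\mathcal A .
$$

We study the interaction
$$
\Psi_Q+J_{\ell(Q)}\Phi_Q .
$$
Here $\Phi_Q$ is a GUE matrix of size $N=2^{|Q|}$, with entries of variance $1/N$, conditioned on $\|\Phi_Q\|\le3$. The probability of this event is bounded below uniformly in $N$. There are two models.

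* In the *clean model*, $\Psi$ is non-random and translation invariant. We draw one independent matrix for each side length and take the $\Phi_Q$ to be its translates.
* In the *disordered model*, $\Psi$ is random with a translation invariant law, and $K,\gamma$ are non-random. The $\Phi_Q$ are independent of each other and of $\Psi$.

The second model includes the Heisenberg interaction in a bounded i.i.d. field of any strength. Define
$$
\mu=\liminf_{\ell\to\infty}\ \ell^{-d}\log(1/J_\ell).
$$
Multiplying $J_\ell$ by a small constant does not change $\mu$. If $d\ge2$ and $J_\ell=\varepsilon e^{-\ell/\xi}$, then $\mu=0$ for all $\varepsilon,\xi>0$. If $d=1$, then $\mu=0$ for any subexponential decay.

**Theorem 1.** *Suppose $\mu=0$.*

*(i) For every $\Psi$, the clean model is almost surely weakly mixing.*

*(ii) In the Banach space of translation invariant interactions with norm $\sup_Q\|\Psi_Q\|/J_{\ell(Q)}$, the weakly mixing interactions form a dense $G_\delta$.*

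**Theorem 2.** *Suppose $\mu=0$. Then the disordered model is almost surely ergodic. In particular it has no non-constant local integral of motion, however slowly its tails are allowed to decay. Moreover, almost surely, for every local $A$ and any orthonormal eigenbases $\{\psi_j\}$ of the finite volume Hamiltonians,*
$$
\lim_{\Lambda\uparrow\mathbb Z^d}2^{-|\Lambda|}\sum_j|\langle\psi_j,A\psi_j\rangle-\tau(A)|^2=0.\tag{3}
$$

For small positive $\mu$, which includes slow exponential decay in one dimension, we have a weaker conclusion. Consider the remanent magnetization
$$
m=\lim_{T\to\infty}\frac1T\int_0^T\mathbb E\,\tau(\sigma^z_0\,\alpha_t(\sigma^z_0))\,dt .
$$
In a localized phase like that of [Im], $m$ should tend to $1$ as the couplings between the spins tend to zero.

**Theorem 3.** *In the disordered model with $\mu<\frac14\log2$ we have $m\le1-c$, where $c>0$ depends only on $\mu$.*

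## The recursion and the weight function

We begin in finite dimensions, on $\mathbb C^N\otimes\mathbb C^M$. The first factor will be a cube and the second its surroundings. No estimate will depend on $M$. Let $\tau$ be the normalized trace and let $\mathcal E$ be the normalized partial trace over the first factor. We identify an operator on one factor with its tensor product with the identity.

Let $x\mapsto S_x$ be a unitary representation on this space of a finite abelian group of order $\nu$. The group will be trivial in the disordered model and a torus in the clean model. Write $B_x=S_xBS_x^*$, and let $P_k$ be the spectral projection belonging to the character $k$. Then
$$
\widetilde B:=\sum_xB_x=\nu\sum_kP_kBP_k.\tag{4}
$$
Let
$$
H=H_1+J\widetilde\Phi,\qquad G=(H-z)^{-1},\qquad z=E+i\eta,\quad \eta>0,
$$
where $H_1$ is any Hermitian matrix commuting with the group and $\Phi$ is an unconditioned GUE matrix on $\mathbb C^N$.

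Let $\{\Pi\}$ be a non-random family of orthogonal projections on $\mathbb C^N$ with sum $I$, such that
$$
\tau(\Pi)\le\theta\ \text{ for each }\Pi,\qquad \sum_\Pi\tau(\Pi\,\Pi_x)\le\theta\ \text{ for each }x\ne0.\tag{5}
$$
The quantity we want to estimate is the return probability
$$
\mathcal R(\eta)=\eta\int_{\mathbb R}e^{-2\eta|t|}\sum_\Pi\tau(\Pi e^{itH}\Pi e^{-itH})\,dt
=\frac\eta\pi\int\sum_\Pi\|\Pi G\Pi\|_2^2\,dE.\tag{6}
$$
The second equality is Plancherel's theorem.

Write $\Phi=(\Gamma+\Gamma^*)/\sqrt2$, where $\Gamma$ has independent complex Gaussian entries of variance $1/N$, and put $\lambda=J/\sqrt2$. For a given $\Pi$ let $g=\Gamma\Pi$. Then
$$
H=H'+\lambda(\widetilde g+\widetilde g^{\,*}),
$$
where $H'$ is independent of $g$ and commutes with the group. Define
$$
G'=(H'-z)^{-1},\qquad \Sigma=\lambda^2\,\mathbb E_g\big[\widetilde g^{\,*}G'\widetilde g\big],\qquad F=(H'-z-\Sigma)^{-1}.\tag{7}
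$$
These operators depend on $\Pi$ and commute with the group. Since $\mathbb E_g\,g^*Bg=\Pi\,\mathcal E(B)$, equation (4) gives
$$
\operatorname{Im}\Sigma=\lambda^2\nu\sum_kP_k\,\Pi Y_k'\,P_k,\qquad Y_k'=\nu\,\mathcal E(P_k\operatorname{Im}G')\ge0.\tag{8}
$$
In particular $F$ exists and $\|F\|\le1/\eta$.

To compare with [FHH], take $\nu=1$. Then $\mathcal E(G')$ is the average of the $N$ diagonal blocks of $G'$, which are $M\times M$ matrices with positive imaginary part. If $\Pi$ has rank one and commutes with $H'$, then on its range
$$
F=-\big(z-H'+\lambda^2\mathcal E(G')\big)^{-1}.
$$
This is their recursion, with $N$ forward neighbours. Our first proposition says that the recursion is accurate when $\theta$ is small.

**Proposition 4.** *For $\eta\le J$,*
$$
\frac\eta\pi\,\mathbb E\int\sum_\Pi\sum_x\|\Pi_x(G-F)\Pi\|_2^2\,dE\le C\theta\nu^5(J/\eta)^4 ,
$$
*where $C$ is an absolute constant.*

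The recursion damps the range of $\Pi$, except in directions where the averaged Green function is close to the boundary of the half space. To measure the spectral mass in these directions we use the weight
$$
w_\delta(Y)=\delta\,\tau\big(Y^{1/2}(Y+\delta)^{-1}Y^{1/2}\big),\qquad Y\ge0,\ \delta>0 .
$$
Put $Y_k=\nu\,\mathcal E(P_k\operatorname{Im}G)$. Unlike $Y'_k$, these matrices do not depend on $\Pi$.

**Proposition 5.** *For every realization of $H$ and all $\delta,\beta>0$,*
$$
\frac1\pi\int\frac1\nu\sum_kw_\delta(Y_k)\,dE\le\delta\beta+\frac{2\eta}\beta+\frac{2\|H-\mathcal EH\|_2^2}{\beta^2}.
$$

Only the part of $H$ that acts on the first factor appears on the right. This is why the next bound is independent of the volume.

**Proposition 6.** *Suppose $W\ge J$ and $\mathbb E\|H-\mathcal EH\|_2^2\le W^2$. For $0<\eta\le J^2/W$,*
$$
\mathbb E\,\mathcal R(\eta)\le C\Big(\frac{\eta W}{J^2}\Big)^{2/5}+C\theta\nu^5\Big(\frac J\eta\Big)^4,\tag{9}
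$$
*where $C$ is an absolute constant.*

We apply this with the first factor equal to the spins in a cube $Q$ of side $\ell$, and with all random variables other than $\Phi_Q$ held fixed. Only terms meeting $Q$ contribute to $H-\mathcal EH$, so by (1) we may take $W=C\ell^d$ in any volume. Since $\mathcal R\ge0$, conditioning on $\|\Phi_Q\|\le3$ only changes the constants in (9).

In the disordered model we take $\nu=1$ and let $\Lambda\uparrow\mathbb Z^d$ using (2). Thus (9) holds in that model for the infinite system, with $\mathcal R$ defined by the first expression in (6).

Next we give a lower bound for $\mathcal R$. Given local projections $p^{(1)},\dots,p^{(n)}$ with disjoint supports, let $\Pi^s$, $s\in\{0,1\}^n$, be their joint spectral projections. Put $h(u)=-u\log u-(1-u)\log(1-u)$.

**Proposition 7.** *Let $\alpha_t$ be a random evolution as above, and suppose that for some $\epsilon\le1/4$*
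$$
\sum_{j=1}^n\eta\int e^{-2\eta|t|}\,\mathbb E\|\alpha_t(p^{(j)})-p^{(j)}\|_2^2\,dt\le\epsilon n .
$$
*Then the family $\{\Pi^s\}$ satisfies $\mathbb E\,\mathcal R(\eta)\ge\frac12e^{-nh(2\epsilon)}$.*

The two bounds are incompatible if a local projection is nearly conserved. For a projection $p\in\mathcal M$ define
$$
\operatorname{osc}(p)=\sup_t\|\alpha_t(p)-p\|_2^2,\qquad
a(p)=\min\Big\{\tau(p),\ 1-\tau(p),\ \inf_{x\ne0}\|p-p_x\|_2^2\Big\}.
$$

**Proposition 8.** *Suppose $\mu=0$. In either model, for each $a>0$ there is $\epsilon>0$ such that every non-random local projection $p$ with $a(p)\ge a$ satisfies $\operatorname{osc}(p)\ge\epsilon$ almost surely.*

It is essential that $\epsilon$ does not depend on the size of the support of $p$. Assuming the propositions, we can now prove the theorems.

**Proof of Theorems 1 and 2.** Local projections are $\|\cdot\|_2$-dense among the projections of $\mathcal M$. Indeed, let $e$ be a projection, $B$ its conditional expectation onto a box, and $p=1_{[1/2,1]}(B)$. Then
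$$
\|p-e\|_2^2=\tau(\min\{B,1-B\})\le2\tau(B-B^2)=2\|e-B\|_2^2,
$$
which tends to zero as the box grows. Fix a countable dense set of local projections. Almost surely the conclusion of Proposition 8 holds for all its members and all rational $a$. Take such a realization.

Suppose it is not ergodic. Then the time averages of some self-adjoint $A$ converge in $L^2$ to a non-scalar invariant element. This element lies in $\mathcal M$, because the averages are bounded in norm. One of its spectral projections is an invariant projection $e\ne0,I$.

Approximation by local observables shows that
$$
\tau(B^*B_x)\to|\tau(B)|^2\quad\text{as }|x|\to\infty,\qquad B\in L^2.\tag{10}
$$
Hence $\|e-e_x\|_2^2\to2\tau(e)(1-\tau(e))>0$. Also $e_x\ne e$ for $x\ne0$, since otherwise $e_{jx}=e$ for all integers $j$. So $a(e)>a$ for some rational $a>0$.

The function $a(\cdot)$ is continuous in $L^2$, and $\operatorname{osc}(p)\le4\|p-e\|_2^2$. A member $p$ of our countable set close enough to $e$ therefore contradicts Proposition 8. This proves ergodicity in both models.

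The diagonal matrix elements in (3) do not change when $A$ is replaced by its finite volume time average. So the expression under the limit in (3) is at most
$$
\Big\|\frac1T\int_0^T\alpha^\Lambda_t(A)\,dt-\tau(A)\Big\|_2^2 .
$$
Letting first $\Lambda\uparrow\mathbb Z^d$ and then $T\to\infty$ completes the proof of Theorem 2.

For a translation invariant interaction, ergodicity implies weak mixing. By Wiener's theorem it suffices to exclude an eigenvalue $\omega\ne0$ of the evolution on $L^2$. If there were one, averaging $e^{-i\omega t}\alpha_t(A)$ for a suitable $A$ would give $0\ne u\in\mathcal M$ with $\alpha_t(u)=e^{i\omega t}u$, and hence $\tau(u)=0$. The elements $u^*u$, $uu^*$ and $u^*u_x$ are invariant, so they are scalars. After normalization $u$ is unitary and $|\tau(u^*u_x)|=1$ for all $x$, contrary to (10). This proves Theorem 1(i).

By (2), the function $\|T^{-1}\int_0^T\alpha_t(A)\,dt-\tau(A)\|_2$ is continuous on the Banach space in (ii). Ergodicity says that its infimum over $T$ vanishes for a countable dense set of local $A$, which is a $G_\delta$ condition. Density follows from (i) with $\varepsilon J_\ell$ in place of $J_\ell$, since the perturbation then has norm at most $3\varepsilon$. ∎

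**Proof of Theorem 3.** Use the $n=\ell^d$ projections $(1+\sigma^z_x)/2$, $x\in Q$, so that $\theta=2^{-n}$. Put $\kappa=(\theta W^4/J_\ell^4)^{1/11}$. Along a sequence of side lengths,
$$
\kappa=\exp\big(-n(\log2-4\mu+o(1))/11\big).
$$
With $\eta=\kappa^{5/2}J_\ell^2/W$, inequality (9) gives $\mathbb E\mathcal R(\eta)\le C\kappa$.

By the spectral theorem, the mean of $\mathbb E\,\tau(\sigma_x^z\alpha_t(\sigma_x^z))$ against $\eta e^{-2\eta|t|}dt$ is at least $m$. If $m\ge1/2$, Proposition 7 therefore applies with $\epsilon=(1-m)/2$. Letting $\ell\to\infty$ we find $h(1-m)\ge(\log2-4\mu)/11$, which bounds $m$ away from $1$. ∎

## Proofs

We first justify the recursion and then estimate the weight by means of the projection formula of [FHH]. These two steps give the upper bound on the return probability. The lower bound is a counting argument. We finish with Proposition 8, where the two models need separate treatment.

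We will repeatedly use the identity
$$
\frac\eta\pi\int\|GB\|_2^2\,dE=\frac\eta\pi\int\|BG\|_2^2\,dE=\|B\|_2^2,\tag{11}
$$
valid for $B$ independent of $E$, and the same identity for $G'$. For $F$ we have instead
$$
\operatorname{Im}F=F^*(\eta+\operatorname{Im}\Sigma)F,\qquad \frac1\pi\int\tau(\Pi\operatorname{Im}F)\,dE=\tau(\Pi).\tag{12}
$$
To see the second equation, note that $\tau(\Pi F(z))$ is a Herglotz function with $-iy\,\tau(\Pi F(iy))\to\tau(\Pi)$ as $y\to\infty$. It is therefore the Stieltjes transform of a measure of mass $\tau(\Pi)$.

**Proof of Proposition 4.** Multiplying out gives $(H-z)(I-\lambda G'\widetilde g)=F^{-1}+\Delta$, where
$$
\Delta=\lambda\widetilde g^{\,*}-\lambda^2\widetilde gG'\widetilde g-\big(\lambda^2\widetilde g^{\,*}G'\widetilde g-\Sigma\big).
$$
Thus
$$
G-F=-\lambda G'\widetilde gF-G\Delta F.\tag{13}
$$

If $B$ is independent of $g$, then $\mathbb E\,gg^*=\tau(\Pi)I$ and $\mathbb E\,g^*g=\Pi$ give
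$$
\mathbb E_g\|g_x^*B\|_2^2=\mathbb E_g\|Bg_x\|_2^2=\tau(\Pi)\|B\|_2^2,\qquad \mathbb E_g\|g_xB\|_2^2=\|\Pi_xB\|_2^2.\tag{14}
$$
For independent standard complex Gaussians $\zeta_i$ and vectors $v_{ij}$ in a Hilbert space, Wick's formula gives
$$
\mathbb E\Big\|\sum(\bar\zeta_i\zeta_j-\delta_{ij})v_{ij}\Big\|^2=\sum\|v_{ij}\|^2,\qquad
\mathbb E\Big\|\sum\zeta_i\zeta_jv_{ij}\Big\|^2\le2\sum\|v_{ij}\|^2 .
$$
So in the second moments of the quadratic terms of $\Delta$ we may replace one factor $g$ by an independent copy, at the cost of at most a factor $2$.

Now use (14) and $\|F\|,\|G'\|\le1/\eta$. For all $x,y$ we obtain
$$
\begin{aligned}
\mathbb E_g\|g_x^*F\Pi\|_2^2&\le\theta\|F\Pi\|_2^2,\\
\mathbb E_g\|\Pi_xG'g_yF\Pi\|_2^2&\le\eta^{-2}\,\mathbb E_g\|\Pi_xG'g_y\|_2^2\le\theta\eta^{-2}\|\Pi G'\|_2^2,\\
\mathbb E_g\|g_xG'g_yF\Pi\|_2^2&\le2\,\mathbb E_g\|\Pi_xG'g_yF\Pi\|_2^2\le2\theta\eta^{-2}\|\Pi G'\|_2^2,\\
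\mathbb E_g\|(g_x^*G'g_y-\mathbb E_g\,g_x^*G'g_y)F\Pi\|_2^2&\le\theta\,\mathbb E_g\|G'g_yF\Pi\|_2^2\le\theta\eta^{-2}\|F\Pi\|_2^2 .
\end{aligned}
$$
Each $\widetilde g$ is a sum of $\nu$ terms. Since $\|G\|\le1/\eta$ and $\eta\le J$, equation (13) yields
$$
\mathbb E_g\|\Pi_x(G-F)\Pi\|_2^2\le C\theta\nu^4(J/\eta)^4\big(\|F\Pi\|_2^2+\|\Pi G'\|_2^2\big).
$$
By (11) and (12), the integral of the last bracket against $\eta\,dE/\pi$ is at most $2\tau(\Pi)$. Summing over $x$ and $\Pi$ proves the proposition. ∎

Notice that we did not need $\mathcal E(G')$ to be close to a non-random matrix, which we would not know how to prove for large $M$. We only used its independence of $g$.

**Proof of Proposition 5.** Let $A_1,A_2\ge0$ have invertible sum and let $Z_j=A_j^{1/2}U_j$. The formula of [FHH] is
$$
(Z_1+Z_2)^*(A_1+A_2)^{-1}(Z_1+Z_2)=[U_1^*,U_2^*]\,P\begin{bmatrix}U_1\\U_2\end{bmatrix}\le U_1^*U_1+U_2^*U_2,
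$$
where
$$
P=\begin{bmatrix}A_1^{1/2}\\A_2^{1/2}\end{bmatrix}(A_1+A_2)^{-1}[A_1^{1/2},A_2^{1/2}]
$$
is an orthogonal projection. The resulting inequality is the operator Schwarz inequality of [LR].

Take $A_1=Y$, $A_2=\delta$, $U_1=I-B$ and $U_2=\delta^{-1/2}Y^{1/2}B$, so that $Z_1+Z_2=Y^{1/2}$. We find that for any matrix $B$
$$
w_\delta(Y)\le\delta\|I-B\|_2^2+\tau(B^*YB).
$$
Let $B$ act on the second factor and average over $k$. Since $\nu^{-1}\sum_kY_k=\mathcal E(\operatorname{Im}G)$ and $\operatorname{Im}G=\eta G^*G$,
$$
\frac1\nu\sum_kw_\delta(Y_k)\le\delta\|I-B\|_2^2+\eta\|GB\|_2^2 .\tag{15}
$$

Put $V=H-\mathcal EH$ and $D=(\mathcal EH-z-i\beta)^{-1}$, and choose $B=(\mathcal EH-z)D$. Then
$$
I-B=-i\beta D,\qquad GB=D-GVD .
$$
We have $\|D\|\le1/\beta$ and $\pi^{-1}\int\|D\|_2^2\,dE\le1/\beta$. Integrating (15), and using (11) for $GV$, gives the result. ∎

**Proof of Proposition 6.** For a quantity $u$ depending on $E$ and $\Pi$, write
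$$
\mathcal I[u]=\frac\eta\pi\,\mathbb E\int\sum_\Pi u\,dE .
$$
Put $G_k=\sqrt\nu\,\Pi P_kG\Pi$ and $F_k=\sqrt\nu\,\Pi P_kF\Pi$. If $B$ commutes with the group, (4) shows that
$$
\sum_x\|\Pi_xB\Pi\|_2^2=\nu\sum_k\|\Pi P_kB\Pi\|_2^2 .
$$
By (6) and Proposition 4 we therefore have
$$
\mathbb E\mathcal R\le\mathcal I\Big[\sum_k\|G_k\|_2^2\Big],\qquad
\mathcal I\Big[\sum_k\|G_k-F_k\|_2^2\Big]\le C\theta\nu^5(J/\eta)^4.\tag{16}
$$
So it suffices to estimate $\mathcal I[\sum_k\|F_k\|_2^2]$.

Let $\chi(y)=\delta/(\delta+y)$. Since $1\le y/\delta+\chi(y)$ and $0\le\chi\le1$ for $y\ge0$,
$$
\begin{aligned}
\|F_k\|_2^2\le{}&\delta^{-1}\tau(F_k^*Y_k'F_k)+\tau\big(F_k^*(\chi(Y_k')-\chi(Y_k))F_k\big)\\
&+2\tau(G_k^*\chi(Y_k)G_k)+2\|G_k-F_k\|_2^2 .
\end{aligned}\tag{17}
$$
The last term is covered by (16). We treat the other three in order.

By (8) and (12), $\lambda^2\sum_k\tau(F_k^*Y_k'F_k)\le\tau(\Pi\operatorname{Im}F)$. So the first term contributes at most
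$$
\frac{\eta}{\lambda^2\delta}.\tag{18}
$$

For the second term, the resolvent identity and the contractivity of $\mathcal E$ give
$$
\|\chi(Y_k')-\chi(Y_k)\|_1\le\delta^{-1}\|Y_k'-Y_k\|_1\le\nu\delta^{-1}\|G-G'\|_1 .
$$
Also $F_kF_k^*\le\nu\eta^{-2}\Pi$, and $\tau(\Pi|B|)=\tau(\Pi)\|B\|_1$ when $B$ acts on the second factor. Hence the sum over $k$ of the second term is at most
$$
\nu^3\eta^{-2}\delta^{-1}\tau(\Pi)\,\|G-G'\|_1 .
$$
Since $g=g\Pi$, Hölder's inequality gives
$$
\|G-G'\|_1\le\lambda\sum_x\big(\|Gg_x\|_2\|\Pi_xG'\|_2+\|G\Pi_x\|_2\|g_x^*G'\|_2\big).
$$
By the Schwarz inequality, (11) and $\mathbb E\|g\|_2^2=\tau(\Pi)$, the expected integral of this against $\eta\,dE/\pi$ is at most $2\nu\lambda\theta$. So the second term contributes at most
$$
\frac{2\nu^4\lambda\theta}{\eta^2\delta}.\tag{19}
$$

For the third term, (4) gives $G_kG_k^*=\Pi GP_k\widetilde\Pi P_kG^*\Pi$. We have $\widetilde\Pi\le2+O$, where $O=(\widetilde\Pi-2)_+$ commutes with the group. The non-zero eigenvalues of $\widetilde\Pi$ are those of the block Gram matrix $(\Pi_x\Pi_y)_{x,y}$ on $\bigoplus_x\operatorname{Ran}\Pi_x$, whose diagonal blocks are identities. Since $(t-2)_+\le(t-1)^2$, assumption (5) gives
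$$
\sum_\Pi\tau(O)\le\sum_\Pi\sum_{x\ne y}\tau(\Pi_x\Pi_y)\le\nu^2\theta .
$$
Because $\Pi$ commutes with $\chi(Y_k)$,
$$
\sum_k\tau(G_k^*\chi(Y_k)G_k)\le\frac2\eta\sum_k\tau\big(\chi(Y_k)\,\Pi\,P_k\operatorname{Im}G\big)+\tau(GOG^*).
$$
Now we sum over $\Pi$, using that $Y_k$ does not depend on it:
$$
\sum_\Pi\tau\big(\chi(Y_k)\,\Pi\,P_k\operatorname{Im}G\big)=\frac1\nu\,\tau(\chi(Y_k)Y_k)=\frac1\nu\,w_\delta(Y_k).
$$
By Proposition 5 and (11), the third term contributes at most
$$
C\Big(\delta\beta+\frac\eta\beta+\frac{W^2}{\beta^2}+\nu^2\theta\Big).\tag{20}
$$

Finally put $\kappa=(\eta W/J^2)^{2/5}\le1$, and choose $\beta=W\kappa^{-1/2}$ and $\delta=\kappa^{3/2}/W$. Then (18) and the first three terms of (20) are at most $C\kappa$. Moreover $J/(\eta^2\delta)=\kappa(J/\eta)^3\le(J/\eta)^4$, which takes care of (19). This proves (9). ∎

**Proof of Proposition 7.** Define
$$
\varrho(s,s')=\eta\int e^{-2\eta|t|}\,\mathbb E\,\tau(\Pi^s\alpha_t(\Pi^{s'}))\,dt .
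$$
This is a probability distribution on pairs $(s,s')$. As a matrix it is positive semidefinite, because $\alpha_t$ is a unitary group on $L^2$ and $e^{-2\eta|t|}$ has a positive Fourier transform. In particular
$$
2\varrho(s,s')\le\varrho(s,s)+\varrho(s',s').
$$

For projections $p,q$ we have $\tau(p(1-q))+\tau((1-p)q)=\|p-q\|_2^2$. So the hypothesis says that the mean Hamming distance between $s$ and $s'$ is at most $\epsilon n$. The distance is then at most $2\epsilon n$ with probability at least $1/2$. A Hamming ball of this radius has at most $e^{nh(2\epsilon)}$ points. Therefore
$$
\frac12\le e^{nh(2\epsilon)}\sum_s\varrho(s,s)=e^{nh(2\epsilon)}\,\mathbb E\mathcal R(\eta).\qquad∎
$$

**Proof of Proposition 8.** Put $b=a/(5+15d/\gamma)$ and choose $\epsilon\in(0,1/4]$ with $h(2\epsilon)<b/3$. Suppose that $p$ is supported in a cube of side $r$, that $a(p)\ge a$, and that $\operatorname{osc}(p)<\epsilon$ with positive probability.

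Let $\mathcal F_j$ be generated by $\Psi$ and the $\Phi_Q$ with $\ell(Q)\le j$. By martingale convergence we can fix $j$ such that
$$
c_0=\mathbb P\big(\mathbb E[\operatorname{osc}(p)\mid\mathcal F_j]<\epsilon\big)>0 .
$$
Let $Q$ be a cube of large side $\ell>j$. Consider the $n_0\asymp\ell^d$ points $y\in3r\mathbb Z^d$ for which $p_y$ is supported in $Q$. Let $S$ consist of those with $\mathbb E[\operatorname{osc}(p_y)\mid\mathcal F_j]<\epsilon$.

By translation invariance of the law, $\mathbb E|S|=c_0n_0$. We can therefore fix the variables in $\mathcal F_j$ so that $n=|S|\ge c_0n_0$. Write $\mathbb E'$ for the expectation over the remaining variables, which include $\Phi_Q$. The constants below do not depend on the values we fixed.

Let $\Pi^s$ be the joint spectral projections of the $p_y$, $y\in S$. They are now non-random, and
$$
\tau(\Pi^s)\le(1-a)^n\le\theta:=e^{-an}.
$$
Set $\eta=e^{-bn}$. Proposition 7 gives $\mathbb E'\mathcal R(\eta)\ge\frac12e^{-nh(2\epsilon)}$.

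Since $\mu=0$, we can let $\ell\to\infty$ along a sequence on which $J_\ell=e^{-o(n)}$. Also $W=C\ell^d=e^{o(n)}$, so eventually $\eta\le J_\ell^2/W$. We will show that
$$
\mathbb E'\mathcal R(\eta)\le e^{-2bn/5+o(n)},\tag{21}
$$
which contradicts the choice of $\epsilon$.

### Case of the disordered model

Here (9) holds for the infinite system with $\nu=1$. Its first term is $e^{-2bn/5+o(n)}$. Its second term is at most $Ce^{-(a-4b)n}\le Ce^{-bn}$. This proves (21).

### Case of the clean model

We pass to the torus of side $L=\lceil\eta^{-3/\gamma}\rceil$, keeping all terms of the interaction with side at most $L/2$. Using (2), compare both evolutions with the one in a box of side $\lfloor L/3\rfloor$ centred on $Q$. Splitting the time integral at $|t|=\eta^{-2}$, we see that the two return probabilities differ by at most
$$
C2^n\ell^de^{C\eta^{-2}-c\eta^{-3}}+e^{-2/\eta}.
$$
This is less than $\eta$ for large $\ell$, so it suffices to prove (21) on the torus. There the Hamiltonian has the form $H_1+J_\ell\widetilde\Phi$, for the group of $\nu=L^d$ translations.

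We must verify the second condition in (5). Represent $x\ne0$ by a vector with $|x|_\infty\le L/2$. Since $L>4\ell$ for large $\ell$, the cubes $Q$ and $Q+x$ intersect on the torus just as they do in $\mathbb Z^d$. Write $x=v+u$ with $v\in3r\mathbb Z^d$ and $|u|_\infty\le3r/2$. Among the $p_{y'}$, $y'\in 3r\mathbb Z^d$, only $p_{y+v}$ can overlap $p_{y+x}$.

Consider the probability distribution $\tau(\Pi^s(\Pi^{s'})_x)$ on pairs $(s,s')$. The trace factorizes over disjoint supports. So the groups
$$
(s_{y+v},\,s'_y),\qquad y\in3r\mathbb Z^d,
$$
are independent, where entries with index outside $S$ are omitted. The sum in (5) is the probability that $s=s'$.

If $v=0$, this probability is $(1-\|p-p_x\|_2^2)^n\le(1-a)^n$. If $v\ne0$, reveal the groups in order of increasing $y\cdot v$. Then $s_y$ is revealed before $s'_y$. The latter is independent of all earlier groups and takes each value with probability at most $1-a$. The probability is again at most $(1-a)^n$, so (5) holds.

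Proposition 6 now applies. The first term of (9) is as before. By the choice of $b$, the second is at most
$$
Ce^{-an}\eta^{-15d/\gamma-4}=Ce^{-bn}.
$$
This proves (21) in this case too, and completes the proof. ∎
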